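\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage[textheight=8.75in, textwidth=6.85in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\A}{\mathbb A}
\newcommand{\Fpp}{\F_{p^2}}
\newcommand{\Zh}{\widehat{\Z}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\fg}{\mathfrak g}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tors}{\mathrm{tors}}
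\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title[Rational torsion on modular Jacobians]{Rational torsion on modular Jacobians: eta products and supersingular cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the generalized Ogg conjecture: for every $N\ge1$, each rational torsion point of $J_0(N)$ is the class of a rational cuspidal divisor. We prove the same for $J_1(N)$, which settles conjectures of Conrad--Edixhoven--Stein and of Derickx--Etropolski--van Hoeij--Morrow--Zureick-Brown. No prime is excluded. To a point of order $m$ we attach a sequence of product exponents modulo $m$, and we use the unbounded denominators theorem to show that it is periodic. Such a sequence comes from a modular unit unless it has nonzero weight. We rule out nonzero weight by evaluating $\eta(\ell\tau)/\eta(\tau)$ around cycles of supersingular isogenies.
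\end{abstract}

\maketitle

\section{Introduction and statement of results}\label{sec:intro}

The cusps of a modular curve are the evident source of torsion on its Jacobian. Let $N\ge1$, let $\Gamma$ be $\Gamma_0(N)$ or $\Gamma_1(N)$, and let $X$ be the corresponding curve, with Jacobian $J$. We use the model over $\Q$ whose function field consists of the modular functions for $\Gamma$ with rational Fourier coefficients. (For $\Gamma_1(N)$ it is isomorphic over $\Q$, by a map preserving the set of cusps, to the model that classifies points of order $N$.) By the Manin--Drinfeld theorem, the degree zero divisors supported on the cusps generate a finite subgroup $C$ of $J$. Let $\cC(X)$ be the group of classes of those cuspidal divisors that are themselves defined over $\Q$. Then
\begin{equation}\label{eq:chain}
\cC(X)\ \subseteq\ C(\Q)\ \subseteq\ J(\Q)_{\tors}.
\end{equation}

Ogg \cite{Ogg} conjectured that these groups agree for $X_0(N)$ when $N$ is prime, and Mazur \cite{Mazur} proved this with his theory of the Eisenstein ideal. For composite $N$, that method has been extended by Lorenzini \cite{Lorenzini} and Ling \cite{Ling} for prime powers, by Ohta \cite{Ohta2} and Ribet--Wake \cite{RibetWake} for squarefree $N$, and by Ren \cite{Ren} and Yoo \cite{Yoo2} in general. Each of these results omits some primes. The strongest one that we know of is Yoo's. It gives equality of the $p$-primary parts in \eqref{eq:chain} when $p\ge5$ and $p^2\nmid N$, and also for $p=3$ under a further hypothesis on $N$. This leaves the prime $2$ and the primes whose square divides $N$. Even the first inclusion in \eqref{eq:chain} had been shown to be an equality only for special families of levels; see \cite{WangYang,GYYY}. For $X_1(N)$ with $N$ prime, Ohta \cite{Ohta1} proved equality up to $2$-torsion, and many small levels have been checked by computation \cite{CES,DEHMZ}.

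\medskip
\noindent
\textbf{Conjecture (generalized Ogg conjecture).}
\emph{For every $N\ge1$, both inclusions in \eqref{eq:chain} are equalities.}

\smallskip
\begin{remark}
For $X_0(N)$, the name usually refers to the second inclusion. Equality in the first is a question of Ribet and a conjecture of Yoo; see \cite[\S1]{Yoo1}. For $X_1(N)$, the conjecture is due to Conrad, Edixhoven and Stein \cite{CES} when $N$ is prime, and to Derickx, Etropolski, van Hoeij, Morrow and Zureick-Brown \cite{DEHMZ} in general.
\end{remark}

We prove the conjecture at all levels and all primes.

\begin{theorem}\label{thm:main}
For every $N\ge1$, we have
\[
J_0(N)(\Q)_{\tors}=\cC(X_0(N))\qquad\text{and}\qquad J_1(N)(\Q)_{\tors}=\cC(X_1(N)).
\]
\end{theorem}

Yoo \cite{Yoo1} has computed the structure of $\cC(X_0(N))$ for every $N$, so $J_0(N)(\Q)_{\tors}$ is now known explicitly. We also obtain the conjecture of \cite{CES} in its original, slightly stronger, form.

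\begin{corollary}\label{cor:CES}
If $N$ is prime, then $J_1(N)(\Q)_{\tors}$ is generated by differences of $\Q$-rational cusps.
\end{corollary}

The proof rests on two further theorems. Let $q=e^{2\pi i\tau}$. If $P\in J(\Q)$ is killed by $m$, then $P$ is the class of a divisor $D$ over $\Q$, and $mD=\dv(g)$ for some $g\in\Q(X)$. The first theorem says that, modulo $m$-th powers, $g$ has the product expansion of a Siegel unit or an eta quotient.

\begin{theorem}[Periodicity of exponents]\label{thm:periodic}
In this situation, we have
\[
g\ =\ a\,H(q)^m\prod_{n=1}^{\infty}(1-q^n)^{c(n)}
\]
with $a\in\Q^\times$, $H\in\Frac\Z[[q]]$ and $c(n)\in\Z$. The residue $c(n)\bmod m$ depends only on $\pm n\bmod N$. If $X=X_0(N)$, then it depends only on $\gcd(n,N)$.
\end{theorem}

An even periodic sequence $c$ is the sequence of exponents of a modular form of weight $c(N)/2$ with no zeros on the upper half-plane $\HH$. We need a modular \emph{function}, so we must show that $c(N)\equiv0\pmod m$. The basic example to exclude is the constant sequence, which belongs to $\eta(\tau)=q^{1/24}\prod(1-q^n)$.

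For this we use an idea of Ono \cite{Ono}. In his work on the divided beta family, he showed that the values of $\Delta(\ell\tau)/\Delta(\tau)$ at supersingular points in characteristic $p$ are twelfth powers in $\Fpp^\times$. His method is to pass to \emph{Deuring models}, on which the $p^2$-power Frobenius is the scalar $-p$, so that roots of $\Delta$ living on congruence covers can be evaluated over $\Fpp$. We run the argument in the opposite direction. A root that lives on a congruence cover must be rational at the supersingular points, and so we can show that a root does not exist by computing supersingular values.

For $M\ge3$, let $Y(M)$ be the moduli scheme over $\Z[1/M,\zeta_M]$ of elliptic curves with a basis of the $M$-torsion whose Weil pairing is $\zeta_M$. If $\ell\equiv1\pmod M$ is prime and $M\ell\mid M'$, then $\tau\mapsto\tau$ and $\tau\mapsto\ell\tau$ define maps $\pi_1,\pi_2\colon Y(M')\to Y(M)$. A \emph{cycle} is a sequence of points $z_1,\dots,z_n$ of $Y(M')$ with $\pi_2(z_i)=\pi_1(z_{i+1})$, where indices are read modulo $n$. We set
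\[
\rho_\ell(\tau)\ :=\ \frac{\eta(\ell\tau)}{\eta(\tau)} .
\]

\begin{theorem}[Supersingular cycles]\label{thm:cycles}
Suppose that $12\mid M$, that $\ell\equiv1\pmod M$ is prime, and that $24M\ell\mid M'$. Let $p\equiv-1\pmod{M'}$ be prime. Then every supersingular point of $Y(M')$ in characteristic $p$ is defined over $\Fpp$, and there is a cycle $z_1,\dots,z_n$ of such points for which
\[
\rho_\ell(z_1)\rho_\ell(z_2)\cdots\rho_\ell(z_n)
\]
generates $\Fpp^\times$ modulo $\frac{p+1}2$-th powers.
\end{theorem}

\subsection*{Overview of the proofs}
Mazur's method records a torsion point by the reduction of the logarithmic derivative $dg/g$. This sees only the products $nc(n)$, and it can vanish for a nonzero point (see \S\ref{subsec:27}). We keep the whole sequence $c\bmod m$. By the unbounded denominators theorem of Calegari, Dimitrov and Tang \cite{CDT}, this sequence determines $g^{1/m}$ up to a function on a congruence subgroup. That is the deepest input to the proof, and it takes the place of the $q$-expansion principle.

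The Eichler--Shimura relation controls $c$ at the primes not dividing $Nm$. At the remaining primes we use a multiplicative version of the main lemma of Atkin and Lehner \cite{AtkinLehner}, and this gives Theorem~\ref{thm:periodic}. If $c(N)\not\equiv0\pmod m$, then a nontrivial power of $\rho_\ell$ would be a coboundary on the supersingular isogeny graph, modulo $m$-th powers. Theorem~\ref{thm:cycles} forbids this. It follows that $P$ differs from a rational cuspidal class by a congruence character of $\Gamma$, and we finish by showing that all the characters that can occur come from modular units.

Two earlier works should be mentioned besides those above. Kohnen and Mason \cite{KohnenMason} studied functions such as $g^{1/m}$ through the arithmetic of their product exponents. Vatsal \cite{Vatsal} used supersingular points, together with a theorem of Ihara, to recognize certain abelian covers of $X_0(N)$ as congruence covers.

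Section~\ref{sec:exponents} defines the exponents, Section~\ref{sec:periodic} proves Theorem~\ref{thm:periodic}, and Section~\ref{sec:ss} proves Theorem~\ref{thm:cycles} and applies it to the weight. Section~\ref{sec:characters} treats congruence characters, Section~\ref{sec:proof} deduces Theorem~\ref{thm:main}, and Section~\ref{sec:examples} works out the levels $17$ and $27$.

\section{Roots of modular functions and their exponents}\label{sec:exponents}

Here we set up the invariant that we use to study torsion points. An integer $m\ge1$ is fixed throughout, and we write $e(y)=e^{2\pi iy}$.

\subsection{Bounded denominators}
Let $\cF$ be the field of modular functions for congruence subgroups that have algebraic Fourier coefficients. We use the following standard facts \cite[Ch.~3 and 6]{Shimura}. The field $\cF$ is stable under $\GL_2^+(\Q)$. An element of $\cF$ that is holomorphic on $\HH$ has coefficients in a number field, with bounded denominators, and any element becomes holomorphic after multiplication by a suitable nonzero polynomial in $j$ with integer coefficients. Thus $\cF$ lies in the field
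\[
\cK\ :=\ \bigcup_{L,M}\Frac\bigl(\cO_L[[q^{1/M}]]\bigr),
\]
where $L$ runs over number fields and $M$ over positive integers. This field is stable under $\tau\mapsto a\tau+b$ for $a\in\Q_{>0}$ and $b\in\Q$. The rings $\cO_L((q^{1/M}))$ are integrally closed, and so:
\begin{equation}\label{eq:normal}
\text{if $f\in\cK$ and $f^m$ has algebraic integer coefficients, then so does $f$.}
\end{equation}

\begin{theorem}[Calegari--Dimitrov--Tang {\cite[Thm.~1.0.1 and \S6.3]{CDT}}]\label{thm:CDT}
Let $f$ be a modular form of integral weight for a subgroup of finite index in $\SL_2(\Z)$, holomorphic on $\HH$ and meromorphic at the cusps. If its expansion at $\infty$ lies in $\cO_L[[q^{1/M}]]$ for a number field $L$, then $f$ is modular for a congruence subgroup.
\end{theorem}

Let $\cG$ be the group of nonzero meromorphic functions $G$ on $\HH$ with $G^m\in\cF$, and put
\[
\cV\ :=\ \cG/\cF^\times .
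\]
We write $\cV$ additively. The group $\GL_2^+(\Q)$ acts on it on the right by composition, and we write $x|\alpha$ or $x(\alpha\tau)$ for the action. If a group fixes $G^m$, then it multiplies $G$ by $m$-th roots of unity. Hence every $x\in\cV$ is fixed by a congruence subgroup, and every $G\in\cG$ is a modular function for a subgroup of finite index.

\begin{lemma}\label{lem:UBD}
If the expansion of $G\in\cG$ lies in $\cK$, then $G\in\cF$.
\end{lemma}

\begin{proof}
Multiply $G$ by a polynomial in $j$ so that it is holomorphic on $\HH$, and then by a constant so that $G^m$ has algebraic integer coefficients. By \eqref{eq:normal}, the same is true of $G$. Now apply Theorem~\ref{thm:CDT} to $G\Delta^k$ for large $k$.
\end{proof}

\subsection{Exponents}
For a function $c\colon\Z_{>0}\to\Z$, put
\[
\Pi_c\ :=\ \prod_{n=1}^\infty(1-q^n)^{c(n)/m}\ \in\ 1+q\Q[[q]].
\]
Each element of $1+q\Q[[q]]$ is uniquely a product $\prod(1-q^n)^{a(n)}$ with $a(n)\in\Q$, and it has integer coefficients exactly when all the $a(n)$ are integers. By \eqref{eq:normal}, we have $\Pi_c\in\cK$ if and only if $c\equiv0\pmod m$.

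We say that $G\in\cG$, or its class $x\in\cV$, has \emph{exponent} $c\bmod m$ if $G/\Pi_c\in\cK$. The exponent is a well-defined function $\Z_{>0}\to\Z/m$ when it exists, and it is additive in $x$. Lemma~\ref{lem:UBD} says that \emph{a class is determined by its exponent}.

For a prime $\ell$, let $(V_\ell c)(n)$ be $c(n/\ell)$ if $\ell\mid n$ and $0$ otherwise. Let $c^\flat$ be the function that agrees with $c$ on the integers prime to $\ell$ and vanishes elsewhere. The prime to which $\flat$ refers will always be called $\ell$.

\begin{lemma}\label{lem:ops}
If $x\in\cV$ has exponent $c$, then the following are true.
\begin{enumerate}
\item[(a)] We have $x(\tau+1)=x$, and $x(\ell\tau)$ has exponent $V_\ell c$.
\item[(b)] If $c=V_\ell c'$, then $x(\tau+1/\ell)=x$, and $x(\tau/\ell)$ has exponent $c'$.
\item[(c)] The class $A_\ell x:=\ell x-\sum_{j=0}^{\ell-1}x(\tau+j/\ell)$ has exponent $(\ell-V_\ell)c^\flat$.
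\end{enumerate}
\end{lemma}

\begin{proof}
For (a) and (b), substitute in $\Pi_c$, lifting the zero values of $c$ to $0\in\Z$, and use the fact that a class is determined by its exponent. For (c), the product of $1-e(jn/\ell)q^n$ over $j\bmod\ell$ is $(1-q^n)^\ell$ if $\ell\mid n$, and it is $1-q^{\ell n}$ otherwise. So the sum over $j$ has exponent $\ell(c-c^\flat)+V_\ell c^\flat$.
\end{proof}

\subsection{Siegel products}
Let $c\colon\Z\to\Z$ be even and of period $N$, with $c(0)=0$. With $B_2(y)=y^2-y+\frac16$, define
\[
\fg_c\ :=\ q^{B(c)}\prod_{n=1}^\infty(1-q^n)^{c(n)},\qquad B(c):=\frac N4\sum_{a=0}^{N-1}c(a)B_2(a/N).
\]
If $c$ is the indicator function $\mathbf 1_{\pm a}$ of $\pm a\bmod N$ and $2a\not\equiv0$, then $\fg_c$ is the Siegel function $g_{(a/N,0)}(N\tau)$ up to sign. If $c=\mathbf 1_{N/2}$, then $\fg_c=\eta(N\tau/2)/\eta(N\tau)$. The transformation laws of these functions \cite[Ch.~2]{KubertLang}, \cite{Yang} give the following.

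\begin{lemma}\label{lem:siegel}
For such a function $c$, the following are true.
\begin{enumerate}
\item[(a)] We have $\fg_c\in\cF$, and $\fg_c$ has no zeros or poles on $\HH$.
\item[(b)] If $\gamma\in\Gamma_0(N)$ has lower right entry $d$, then $\fg_c\circ\gamma$ is a constant multiple of $\fg_{c'}$, where $c'(n)=c(dn)$.
\item[(c)] The orders of $\fg_c$ at the cusps $\infty$ and $0$, in parameters of widths $1$ and $N$, are $B(c)$ and $\frac1{24}\sum_{a\bmod N}c(a)$.
\item[(d)] If $c(n)=\sum_{d\mid\gcd(n,N)}s_d$, then $\sum_{d\mid N}s_d=0$ and $\fg_c=\prod_{d\mid N}\eta(d\tau)^{s_d}$.
\end{enumerate}
\end{lemma}

We call $c\colon\Z_{>0}\to\Z/m$ \emph{admissible} if it extends to an even periodic function on $\Z$ with $c(0)=0$. Such a function has an even integral lift $\tilde c$ with the same period and with $\tilde c(0)=0$. Then $\fg_{\tilde c}^{1/m}\in\cG$ has exponent $c$. We write $\mathbf s(c)\in\cV$ for its class.

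\subsection{The exponent of a torsion point}
Let $\cV_N\subset\cV$ consist of the classes of the functions $g^{1/m}$, where $g\in\Q(X_1(N))^\times$ has divisor divisible by $m$. It contains the classes that come from points of $J_0(N)(\Q)$ or $J_1(N)(\Q)$ killed by $m$. For $d$ prime to $N$, choose $\gamma_d\in\Gamma_0(N)$ with lower right entry congruent to $d$ modulo $N$. The diamond operator $x\mapsto x|\gamma_d$ is defined over $\Q$, so it preserves $\cV_N$, and it depends only on $\pm d\bmod N$.

\begin{proposition}\label{prop:hecke}
The following are true.
\begin{enumerate}
\item[(a)] Every $g$ as above has the form $aH^m\prod(1-q^n)^{c(n)}$ with $a\in\Q^\times$, $H\in\Frac\Z[[q]]$ and $c(n)\in\Z$. In particular, every $x\in\cV_N$ has an exponent $c_x$.
\item[(b)] If $x\in\cV_N$ and $d\ge1$ is prime to $Nm$, then $c_x(dn)=c_{x|\gamma_d}(n)$ for all $n\ge1$.
\end{enumerate}
\end{proposition}

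\begin{proof}
(a) The field $\Q(X_1(N))$ lies in the fraction field of the unique factorization domain $\Z[[q]]$. Let $\varpi$ be a prime element that is not associate to a rational prime. The valuation $\ord_\varpi$ is trivial on $\Q^\times$, so its restriction to $\Q(X_1(N))$ is an integer multiple of the valuation at a closed point of the curve. Hence $m\mid\ord_\varpi(g)$. The claim follows, since the units of $\Z[[q]]$ are $\pm(1+q\Z[[q]])$.

(b) It suffices to treat a prime $d=\ell$. Write $\dv(g)=mD$. The function
\[
T_\ell g\ :=\ (g\circ\gamma_\ell)(\ell\tau)\prod_{j=0}^{\ell-1}g\Bigl(\frac{\tau+j}\ell\Bigr)
\]
has divisor $mT_\ell D$. On $\F_\ell$-points of the Jacobian, the Eichler--Shimura relation reads $T_\ell=1+\ell\gamma_\ell^*$. (The normalization can be checked from the congruence $T_\ell f\equiv f\cdot(f\circ\gamma_\ell)^\ell$ of $q$-expansions modulo $\ell$.) Reduction modulo $\ell$ is injective on $m$-torsion, so this relation holds for the class of $D$. Therefore $T_\ell g$ equals $g\cdot(g\circ\gamma_\ell)^\ell$ times a constant and an $m$-th power in $\Q(X_1(N))$.

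Put $x'=x|\gamma_\ell$, and let $c$ and $c'$ be the exponents of $x$ and $x'$. Replacing $\tau$ by $\ell\tau$, we obtain
\[
x'(\ell^2\tau)+\sum_{j=0}^{\ell-1}x(\tau+j/\ell)\ =\ x(\ell\tau)+\ell\,x'(\ell\tau).
\]
By Lemma~\ref{lem:ops}, this gives $(\ell-V_\ell)(c-c^\flat-V_\ell c')=0$. The operator $\ell-V_\ell$ is injective because $\ell$ is a unit modulo $m$. Hence $c(\ell n)=c'(n)$.
\end{proof}

\section{Periodicity of the exponents}\label{sec:periodic}

Proposition~\ref{prop:hecke} says nothing about the primes dividing $Nm$. We handle them one at a time, by subtracting Siegel products and lowering the level. The argument does not distinguish the primes that divide $m$ from the others.

\subsection{Lowering the level}
Every class in $\cV$ is fixed by a congruence subgroup, and $\SL_2(\Q)$ is dense in $\SL_2(\A_f)$. So the action of $\SL_2(\Q)$ on $\cV$ extends uniquely to an action of $\SL_2(\A_f)$ with open stabilizers. For $\alpha\in\GL_2^+(\Q)$, the stabilizer of $x|\alpha$ is the conjugate by $\alpha$ of the stabilizer of $x$. We view $\SL_2(\Q_\ell)$ as a subgroup of $\SL_2(\A_f)$, and we write
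\[
u(b):=\smat1b01,\qquad u^-(b):=\smat10b1 .
\]
For $e\ge0$, let $K_1(\ell^e)\subset\SL_2(\Z_\ell)$ consist of the matrices congruent to $\smat1*01$ modulo $\ell^e$. It is generated by $u(\Z_\ell)$ and $u^-(\ell^e\Z_\ell)$. We say that $x$ has \emph{level at most $e$ at $\ell$} if $K_1(\ell^e)$ fixes $x$. A class with an exponent is fixed by $u(\Zh)$, by Lemma~\ref{lem:ops}(a), and so it has finite level at every prime.

\begin{lemma}\label{lem:descent}
Suppose that $x$ has level at most $e$ at $\ell$, and that its exponent $c$ is supported on the multiples of $\ell$. If $e\ge1$, then $x(\tau/\ell)$ has level at most $e-1$ at $\ell$. If $e=0$, then $c=0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:ops}(b), the class $x$ is fixed by $u(\ell^{-1}\Z)$, and hence by its closure $u(\ell^{-1}\Zh)$. If $e\ge1$, conjugating by $\diag(1,\ell)$ shows that $x(\tau/\ell)$ is fixed by $u(\Z_\ell)$ and $u^-(\ell^{e-1}\Z_\ell)$, as claimed.

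Suppose that $e=0$. Then the stabilizer of $x$ contains the element
\[
u(1/\ell)\,u^-(-\ell)\,u(1/\ell)\smat0{-1}10\ =\ \diag(\ell^{-1},\ell)
\]
of $\SL_2(\Q_\ell)$, and therefore it contains $u(\Q_\ell)$. It also contains $u(\Zh)$, so $x(\tau+\ell^{-j})=x$ for all $j$. Thus $\Pi_c(\zeta q)/\Pi_c(q)\in\cK$ for every root of unity $\zeta$ of $\ell$-power order. By \eqref{eq:normal}, this series has algebraic integer coefficients.

If $c\ne0$, let $n$ be least with $c(n)\ne0$, and lift $c$ so that it vanishes below $n$. The coefficient of $q^n$ in the series is $(1-\zeta^n)c(n)/m$. Choose $\zeta$ so that $\zeta^n$ has order $\ell^2$. Taking the norm to $\Q$ gives $\ell\,(c(n)/m)^{\ell(\ell-1)}\in\Z$. Since $\ell(\ell-1)\ge2$, this forces $m\mid c(n)$, which is a contradiction.
\end{proof}

\subsection{Induction on the bad primes}
We regard periodic functions as locally constant functions on $\Zh$. Such a function has \emph{conductor at most $e$ at $\ell$} if it has a period that is not divisible by $\ell^{e+1}$. If $c$ is admissible, then Lemma~\ref{lem:siegel}(b) shows that the level of $\mathbf s(c)$ at $\ell$ is at most the conductor of $c$ at $\ell$, and that
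\begin{equation}\label{eq:diamond}
\mathbf s(c)\,|\diag(t^{-1},t)\ =\ \mathbf s\bigl(n\mapsto c(tn)\bigr)\qquad(t\in\Zh^\times).
\end{equation}

Let $S$ be a finite set of primes. We call $c\colon\Z_{>0}\to\Z/m$ \emph{periodic away from $S$} if, for each $d\ge1$ whose prime factors lie in $S$, there is an even periodic function $f_d$ with $c(dn)=f_d(n)$ for all $n\ge1$ prime to $S$. These functions form a group, which contains the even periodic functions and is stable under $c\mapsto c(\ell\,\cdot)$ for $\ell\in S$.

\begin{proposition}\label{prop:induction}
Suppose that $x\in\cV$ has an exponent $c$ that is periodic away from $S$ and vanishes on the multiples of a prime $v\notin S$. Then $c$ is admissible. Moreover, if $\ell\in S$ and $x$ has level at most $e$ at $\ell$, then $c$ has conductor at most $e$ at $\ell$.
\end{proposition}

\begin{proof}
We use induction on $\#S$. If $S$ is empty, then $c$ is even and periodic, and $c(0)=0$ because of $v$. Otherwise we fix $\ell\in S$, and we prove both claims by a second induction on $e$.

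By Lemma~\ref{lem:ops}(c), the class $A_\ell x$ has exponent $b:=(\ell-V_\ell)c^\flat$. This function is periodic away from $S\smallsetminus\{\ell\}$ and vanishes on the multiples of $v$. By the first induction it is admissible, and so $A_\ell x=\mathbf s(b)$. Since
\begin{equation}\label{eq:recover}
c^\flat(n)=-b(\ell n)\qquad(\ell\nmid n),
\end{equation}
the function $c^\flat$ is admissible too.

Let $t\in\Z_\ell^\times$ satisfy $t\equiv1\pmod{\ell^e}$. The element $\diag(t^{-1},t)$ of $K_1(\ell^e)$ fixes $x$. As $x$ is also fixed by $u(\Zh)$, this element permutes the classes $x(\tau+j/\ell)$ by $j\mapsto t^2j$. Hence it fixes $A_\ell x$. By \eqref{eq:diamond} and \eqref{eq:recover}, both $b$ and $c^\flat$ are invariant under multiplication of the $\ell$-component by $t$.

We now define a function $c_0$. If $e\ge1$, put $c_0=c^\flat$. If $e=0$, let $c_0(y)$ be the value of $c^\flat$ at the element of $\Zh$ obtained from $y$ by replacing its $\ell$-component with $1$. In both cases $c_0$ is admissible, has conductor at most $e$ at $\ell$, vanishes on the multiples of $v$, and agrees with $c$ on the integers prime to $\ell$.

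Lemma~\ref{lem:descent} applies to $x-\mathbf s(c_0)$. If $e=0$, it gives $c=c_0$, and we are done. If $e\ge1$, it shows that $c-c_0=V_\ell c'$, where $c'$ is the exponent of a class of level at most $e-1$ at $\ell$. The function $c'$ is periodic away from $S$ and vanishes on the multiples of $v$. By the second induction, it is admissible with conductor at most $e-1$ at $\ell$. Hence $c=c_0+V_\ell c'$ is admissible with conductor at most $e$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:periodic}}]
The product formula is Proposition~\ref{prop:hecke}(a). Let $x\in\cV_N$ be the class of $g^{1/m}$, let $c$ be its exponent, and let $S$ be the set of primes dividing $Nm$. For $n$ prime to $S$ we have $c(dn)=c_{x|\gamma_n}(d)$, which depends only on $d$ and $\pm n\bmod N$. So $c$ is periodic away from $S$. The same relation gives
\begin{equation}\label{eq:one}
c(wn)=c(n)\quad\text{for all $n$ and all primes $w\notin S$ with $w\equiv1\pmod N$.}
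\end{equation}

Fix one such prime $v$. By \eqref{eq:one}, the class $x-x(v\tau)$ has exponent $c^*$, where $c^*(n)=c(n)$ if $v\nmid n$ and $c^*(n)=0$ otherwise. This class is fixed by $\Gamma_1(Nv)$, so its level at each prime $\ell\ne v$ is at most $\ord_\ell(N)$. We apply Proposition~\ref{prop:induction}, first to $S$ and then to $S\cup\{\ell\}$ for each $\ell\ne v$. It shows that $c^*$ is even and has period $Nv^j$ for some $j$.

Suppose that $n$ and $n'$ are prime to $v$ and that $n'\equiv\pm n\pmod N$. By Dirichlet's theorem, there is a prime $w$ as in \eqref{eq:one} with $n'\equiv\pm wn\pmod{Nv^j}$. Therefore $c(n')=c(wn)=c(n)$. Removing the factors of $v$ from an integer changes neither its residue modulo $N$ nor the value of $c$. Hence $c(n)$ depends only on $\pm n\bmod N$.

If $X=X_0(N)$, then every $\gamma_d$ fixes $x$. Proposition~\ref{prop:hecke}(b) then shows that $c$ is invariant under $(\Z/N)^\times$, and so $c(n)$ depends only on $\gcd(n,N)$.
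\end{proof}

\section{Supersingular values of the eta ratio}\label{sec:ss}

This section removes the weight. Along one isogeny, $\rho_\ell^2$ is a ratio of values of a weight one form. Around a cycle these values cancel, and what remains is the action of an endomorphism on the invariant differential.

\subsection{The moduli interpretation}
Let $M$, $\ell$ and $M'$ be as in Theorem~\ref{thm:cycles}. The point $\tau$ of $Y(M)$ is the curve $\C/(\Z\tau+\Z)$ with the basis $\mathbf P=(\tau/M,1/M)$. A point $z$ of $Y(M')$ determines the point $\pi_1(z)=(E,\mathbf P)$ of $Y(M)$, together with a subgroup of $E$ of order $\ell$, which over $\C$ is $\langle1/\ell\rangle$. Let $\varphi\colon E\to E'$ be the quotient by this subgroup. Over $\C$, it is multiplication by $\ell$ from $\C/(\Z\tau+\Z)$ to $\C/(\Z\ell\tau+\Z)$. Since $\ell\equiv1\pmod M$, we have $\pi_2(z)=(E',\varphi\mathbf P)$.

The forms $\eta^8$ and $\eta^6$ are nowhere vanishing algebraic modular forms of levels $3$ and $4$ \cite[Prop.~4.5]{Ono}. Their quotient $\theta:=\eta^2$ is a nowhere vanishing form of weight one on $Y(M)$. In the conventions of \cite{KatzMazur}, it satisfies $\theta(E,\mathbf P,\lambda\omega)=\lambda^{-1}\theta(E,\mathbf P,\omega)$.

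\begin{lemma}\label{lem:moduli}
The function $\rho_\ell$ is a unit on $Y(M')$. If $\omega$ and $\omega'$ are nonzero invariant differentials with $\varphi^*\omega'=\omega$, then
\[
\rho_\ell(z)^2\ =\ \ell^{-1}\,\frac{\theta(E',\varphi\mathbf P,\omega')}{\theta(E,\mathbf P,\omega)} .
\]
\end{lemma}

\begin{proof}
Over $\C$, the standard differential of $E'$ pulls back to $\ell$ times that of $E$, and the formula follows from the definition of $\rho_\ell$. The right side is a unit on the normal scheme $Y(M')$. The function $\rho_\ell$ has level $24\ell$ and rational coefficients, so it is a rational function on $Y(M')$ whose square is this unit. Hence it is a unit, and the formula holds on all of $Y(M')$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cycles}}
We work with Deuring models, as in \cite[\S4]{Ono}, and we choose the cycle by strong approximation.

\begin{proof}[Proof of Theorem~\textup{\ref{thm:cycles}}]
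Every supersingular curve in characteristic $p$ has a model over $\Fpp$ whose Frobenius endomorphism is $[-p]$; see \cite[Lem.~4.3]{Ono}. Since $-p\equiv1\pmod{M'}$, all the $M'$-torsion of this model is rational. This proves the first claim.

Fix such a curve $E$, a point $(E,\mathbf P)$ of $Y(M)$, and a nonzero invariant differential $\omega$. The ring $\cO=\End(E)$ is a maximal order in the quaternion algebra ramified at $p$ and $\infty$. Its action on $\omega$ is the residue map $\cO\otimes\Z_p\to\Fpp$, written $\beta\mapsto\bar\beta$. This map sends the elements of reduced norm one onto the group $\mu_{p+1}$. Let $\xi$ be a generator of $\Fpp^\times$. The algebra is split at $\ell$, so strong approximation \cite[Ch.~28]{Voight} gives an element $\beta\in\cO[1/\ell]$ of reduced norm one with
\[
\beta\equiv1\pmod M,\qquad \bar\beta=\xi^{p-1}.
\]
Choose $j\ge1$ such that $\alpha:=\ell^j\beta$ lies in $\cO$. Then $\alpha$ has degree $\ell^{2j}$, and $\alpha\mathbf P=\mathbf P$.

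Factor $\alpha$ into $n=2j$ isogenies of degree $\ell$, and carry $\mathbf P$ along them. The map $\SL_2(\Z/M')\to\SL_2(\Z/M)\times\SL_2(\Z/\ell)$ is onto, so each of these steps comes from a supersingular point $z_i$ of $Y(M')$. The points $z_1,\dots,z_n$ form a cycle. Put $y:=\prod\rho_\ell(z_i)\in\Fpp^\times$.

The differential that pulls back to $\omega$ under $\alpha$ is $\bar\alpha^{-1}\omega$. Multiplying the identities of Lemma~\ref{lem:moduli} around the cycle, we find that
\[
y^2\ =\ \ell^{-2j}\,\frac{\theta(E,\mathbf P,\bar\alpha^{-1}\omega)}{\theta(E,\mathbf P,\omega)}\ =\ \ell^{-2j}\,\bar\alpha\ =\ \ell^{-j}\xi^{p-1}.
\]
Write $y=\xi^i$. Since $\ell$ lies in $\F_p^\times=\langle\xi^{p+1}\rangle$, we have $2i\equiv p-1\pmod{p+1}$. Thus $i\equiv-1\pmod{\frac{p+1}2}$, as required.
\end{proof}

\subsection{Constant exponents}
The consequence that we need says that no nontrivial root of $\eta$ can be imitated by a root of a modular function.

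\begin{corollary}\label{cor:weight}
If $G\in\cG$ has rational Fourier coefficients and constant exponent $k\bmod m$, then $m\mid k$.
\end{corollary}

\begin{proof}
Put $g=G^m$. Choose $M$ divisible by $12$ such that $g$ has level $M$, and choose a prime $\ell\equiv1\pmod M$. The functions $\rho_\ell^{k/m}$ and $G(\ell\tau)/G(\tau)$ lie in $\cG$ and have the same exponent. By Lemma~\ref{lem:UBD}, their quotient $h$ lies in $\cF$. We may normalize it to have rational coefficients, and then
\begin{equation}\label{eq:cobound}
\rho_\ell^{\,k}\ =\ h^m\cdot\frac{\pi_2^*g}{\pi_1^*g}
\end{equation}
in the function field of $Y(M')$, for a suitable multiple $M'$ of $24Mm\ell$.

Since $G$ is meromorphic on $\HH$, the divisor of $g$ on the generic fiber of $Y(M)$ is divisible by $m$. After we invert finitely many primes, $g^{1/m}$ therefore defines an \'etale $\mu_m$-torsor over $Y(M)$, with class $[g]\in H^1(Y(M),\mu_m)$. As $Y(M')$ is normal, \eqref{eq:cobound} gives
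\[
k[\rho_\ell]\ =\ \pi_2^*[g]-\pi_1^*[g]\qquad\text{in }H^1(Y(M'),\mu_m).
\]

Let $p\equiv-1\pmod{M'}$ be a prime that has not been inverted, and let $z_1,\dots,z_n$ be the cycle of Theorem~\ref{thm:cycles}. Pull the last identity back to each $z_i$, and add the results in $H^1(\Fpp,\mu_m)=\Fpp^\times/(\Fpp^\times)^m$. The right side telescopes to zero. Since $m$ divides $\frac{p+1}2$, the left side is $k$ times a generator of this cyclic group of order $m$. Hence $m\mid k$.
\end{proof}

\section{Congruence characters}\label{sec:characters}

The exponent of a torsion point determines $g^{1/m}$ only up to a function on a congruence subgroup. Such a function transforms under $\Gamma$ by a character, and we now show that the same character comes from a Siegel product.

\subsection{Rational characters}
We call a character $\nu$ of $\Gamma$ \emph{rational} if there is a nonzero $F\in\cF$ with rational coefficients such that $F\circ\gamma=\nu(\gamma)F$ for all $\gamma\in\Gamma$. These characters form a group.

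Let $\mathcal U$ be the group of even functions $c\colon\Z/N\to\Z$ with $c(0)=0$. When $\Gamma=\Gamma_0(N)$, we also require that $c(n)$ depend only on $\gcd(n,N)$. By Lemma~\ref{lem:siegel}, the function $\fg_c$ defines a rational character $\nu_c$ for each $c\in\mathcal U$. This character is trivial on the elements of finite order, because each of them has a fixed point in $\HH$, where $\fg_c$ does not vanish.

\begin{proposition}\label{prop:characters}
Suppose that $\Gamma=\Gamma_0(N)$, or that $\Gamma=\Gamma_1(N)$ with $N\ge7$. Then every rational character that is trivial on the elements of finite order equals $\nu_c$ for some $c\in\mathcal U$.
\end{proposition}

A rational character $\nu$ extends to the closure $\widehat\Gamma=\prod_\ell\Gamma_\ell$ of $\Gamma$ in $\SL_2(\Zh)$, and we write $\nu=\prod\nu_\ell$. For $t\in\Zh^\times$, the matrix $\delta_t=\diag(1,t)$ acts on modular functions by applying $\zeta\mapsto\zeta^t$ to their coefficients \cite[Ch.~6]{Shimura}. It fixes $F$, and so
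\begin{equation}\label{eq:reciprocity}
\nu(\delta_t^{-1}\gamma\delta_t)=\nu(\gamma)^t\qquad(\gamma\in\widehat\Gamma).
\end{equation}
We also use three facts about an arbitrary continuous character $\nu_\ell$ of $\Gamma_\ell$.
\begin{enumerate}
\item[(i)] If $\ell\nmid N$, then $\nu_\ell$ is determined by its value on $u(1)$, and its order divides $4$, $3$ or $1$ according as $\ell=2$, $\ell=3$ or $\ell\ge5$. Indeed, the abelianization of $\SL_2(\Z)$ is cyclic of order $12$ and is generated by $u(1)$, and $u(\Z_\ell)$ is a pro-$\ell$ group.
\item[(ii)] If $\diag(t,t^{-1})\in\Gamma_\ell$, then $\nu_\ell$ is trivial on $u((t^2-1)\Z_\ell)$ and on $u^-((t^2-1)N\Z_\ell)$. These elements are commutators.
\item[(iii)] If $2\,\|\,N$, then $\Gamma_2=K_1(2)$ is topologically generated by $u(1)$ and the element $u(1)u^-(-2)$, which has order $4$.
\end{enumerate}

\subsection{The case of $\Gamma_1(N)$}
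Here a character is determined by its values on two parabolic elements, and we correct them one at a time.

\begin{proof}[Proof of Proposition~\textup{\ref{prop:characters}} for $\Gamma_1(N)$]
The group $\widehat\Gamma$ is topologically generated by $T=u(1)$ and $L=u^-(N)$. By Lemma~\ref{lem:siegel}(c), we have
\begin{equation}\label{eq:TL}
\nu_c(T)=e(B(c)),\qquad \nu_c(L)=e\Bigl(-\tfrac1{24}\textstyle\sum_{a\bmod N} c(a)\Bigr).
\end{equation}
Applying \eqref{eq:reciprocity} to $L$ gives $\nu(L)^{t^2-1}=1$ for all $t\in\Zh^\times$, so $\nu(L)^{24}=1$. If $N$ is odd, then (i) improves this to $\nu(L)^{12}=1$. The value $\nu_c(L)$ has order $12$ for $c=\mathbf 1_{\pm1}$, and it has order $24$ for $c=\mathbf 1_{N/2}$ when $N$ is even. So we may assume that $\nu(L)=1$.

Then $\nu$ is trivial on $u^-(N\Zh)$. If $\ell\nmid N$, it follows that $\nu_\ell=1$, because $u(1)$ is conjugate to $u^-(-1)$ in $\SL_2(\Z_\ell)$. If $\ell^e\,\|\,N$ with $e\ge1$, we use (ii) with $t=1+\ell^e$. It shows that the order of $\nu_\ell(u(1))$ divides $\ell^e$ for odd $\ell$, and divides $2^{e+1}$ for $\ell=2$ and $e\ge2$. For $\ell=2$ and $e=1$, the same bound follows from (iii). Thus the order of $\nu(T)$ divides $N$ if $N$ is odd, and it divides $2N$ if $N$ is even.

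Since $N\ge7$, the functions $\mathbf 1_{\pm2}-\mathbf 1_{\pm1}$ and $\mathbf 1_{\pm3}-\mathbf 1_{\pm2}$ lie in $\mathcal U$ and have $\nu_c(L)=1$. Their values $B(c)$ are $\frac{3-N}{2N}$ and $\frac{5-N}{2N}$. These generate $\frac1N\Z$ if $N$ is odd and $\frac1{2N}\Z$ if $N$ is even. So we may also assume that $\nu(T)=1$, and then $\nu=1$.
\end{proof}

\subsection{The case of $\Gamma_0(N)$}
Here we bound the number of rational characters from above, and the number of characters of eta quotients from below.

\begin{proof}[Proof of Proposition~\textup{\ref{prop:characters}} for $\Gamma_0(N)$]
Let $e=\ord_2(N)$, and let $r$ be the number of odd primes dividing $N$. Put
\[
n_2:=4,\ 32,\ 128,\ 256\quad\text{for } e=0,\ e=1,\ e=2,\ e\ge3,\qquad
n_3:=\begin{cases}3&\text{if }3\nmid N,\\ 9&\text{if }3\mid N.\end{cases}
\]
Put $\epsilon_2=2$ if $\Gamma$ has an element of order $4$, and $\epsilon_3=3$ if $\Gamma$ has an element of order $3$. Otherwise these numbers are $1$. Recall that $\epsilon_2=2$ exactly when $4\nmid N$ and no prime congruent to $3$ modulo $4$ divides $N$. Likewise, $\epsilon_3=3$ exactly when $9\nmid N$ and no prime congruent to $2$ modulo $3$ divides $N$.

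\smallskip
\noindent\emph{Upper bound.}
Let $\Phi'$ be the group of continuous characters of $\widehat\Gamma$ that take the values $\pm1$ on diagonal matrices. By \eqref{eq:reciprocity}, it contains the rational characters. Let $\Phi\subset\Phi'$ consist of those characters that are trivial on the elements of finite order in $\Gamma$.

For $\ell\mid N$, the group $\Gamma_\ell$ is topologically generated by $u(1)$, $u^-(N)$ and the diagonal matrices. By (ii), the values of $\nu_\ell$ on the first two have order dividing $8$, $3$ or $1$ according as $\ell=2$, $\ell=3$ or $\ell\ge5$. On the diagonal matrices there are four possibilities for $\nu_\ell$ if $\ell=2$, and two otherwise. When $e=2$ we have $\Gamma_2=\pm K_1(4)$, so the diagonal matrices contribute only a factor $2$. When $e=1$ we use (iii), and when $\ell\nmid N$ we use (i). Altogether, $\#\Phi'\le2^rn_2n_3$.

The character of $\eta^2$ has level $12$, and it lies in $\Phi'$ because $(\Z/12)^\times$ has exponent $2$. It is faithful on every finite subgroup of $\SL_2(\Z)$. So its order in $\Phi'/\Phi$ is $2\epsilon_2\epsilon_3$, and
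\begin{equation}\label{eq:upper}
\#\Phi\ \le\ 2^r\cdot\frac{n_2}{2\epsilon_2}\cdot\frac{n_3}{\epsilon_3}.
\end{equation}

\smallskip
\noindent\emph{Lower bound.}
By Lemma~\ref{lem:siegel}(d), we may identify $\mathcal U$ with the group of formal sums $s=\sum_{d\mid N}s_d[d]$ with $s_d\in\Z$ and $\sum s_d=0$. Consider the homomorphism
\[
s\ \longmapsto\ (a,b,\kappa):=\Bigl(\sum ds_d,\ \sum\frac Nds_d,\ \prod d^{s_d}\Bigr)\ \in\ \Z/24\times\Z/24\times\Q^\times/(\Q^\times)^2,
\]
and let $I$ be its image. By Ligozat's criterion \cite[Prop.~3.2.1]{Ligozat}, the eta quotient $\prod\eta(d\tau)^{s_d}$ is invariant under $\Gamma$ only if $s$ lies in the kernel. So there are at least $\#I$ characters $\nu_c$. They all lie in $\Phi$, and it suffices to show that $\#I$ is at least the right side of \eqref{eq:upper}.

We first show that the $3$-primary part of $I$ has order at least $n_3/\epsilon_3$. Here we read $(a,b)$ modulo $3$. If $3\nmid N$ and $\epsilon_3=1$, then a prime $v\equiv2\pmod3$ divides $N$, and $[v]-[1]$ has $a\ne0$. If $3\mid N$, then $[N]-[1]$ gives $(-1,1)$. If moreover $\epsilon_3=1$, then either $9\mid N$ and $[3]-[1]$ gives $(-1,0)$, or a prime $v\equiv2\pmod 3$ divides $N$ and $[v]-[1]$ gives $(1,0)$. This proves the claim.

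For the $2$-primary part, we read $(a,b)$ modulo $8$. The elements $[v]-[1]$, for odd primes $v\mid N$, show that the odd part of $\kappa$ takes $2^r$ values. It remains to show that the subgroup on which the odd part of $\kappa$ is trivial has order at least $n_2/(2\epsilon_2)$.
\begin{itemize}
\item Suppose that $e=0$. There is nothing to prove if $\epsilon_2=2$. Otherwise a prime $v\equiv3\pmod4$ divides $N$, and $2[v]-2[1]$ has $a=4$. This gives order at least $2$.
\item Suppose that $e=1$. The element $[2]-[1]$ has $a=1$ and $b$ odd, which gives order at least $8$. If $\epsilon_2=1$, then $2[v]-2[1]$, with $v$ as before, has $(a,b)=(4,0)$. This gives order at least $16$.
\item Suppose that $e\ge2$. Modulo $2$, the elements $[2]-[1]$ and $[2^e]-[2]$ have $(a,b)=(1,0)$ and $(0,1)$. So they generate $(\Z/8)^2$, which gives order at least $64$. If $e\ge3$, then $[4]-[2]$ has $a$ and $b$ even and $\kappa=2$. This gives order at least $128$.
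\end{itemize}
The proof is complete.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

The three ingredients now fit together. Periodicity produces a Siegel product, the supersingular cycle shows that its weight can be taken to be zero, and Proposition~\ref{prop:characters} absorbs the remaining character.

\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}}]
The curve $X_1(N)$ has genus zero for $N\le6$, so we may assume that Proposition~\ref{prop:characters} applies. Let $P\in J(\Q)$ be killed by $m$. Since $X$ has a rational point, $P$ is the class of a divisor $D$ over $\Q$. Write $mD=\dv(g)$, where $g\in\Q(X)$ has leading Fourier coefficient $1$. Let $G=g^{1/m}\in\cG$ be the root with leading coefficient $1$, which has rational coefficients.

The function $G$ transforms under $\Gamma$ by a character. This character is trivial on the elements of finite order. Indeed, the order of $G$ at a point of $\HH$ is the ramification index of $\HH\to X$ at that point times a coefficient of $D$.

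By Theorem~\ref{thm:periodic}, the exponent of $G$ has the form $k+c\bmod m$, where $k\in\Z$ is a constant and $c\in\mathcal U$. The function
\[
F\ :=\ G\big/\fg_c^{1/m}
\]
lies in $\cG$, has rational coefficients, and has constant exponent $k$. By Corollary~\ref{cor:weight} we have $m\mid k$, and so $F\in\cF$ by Lemma~\ref{lem:UBD}.

The function $\fg_c^{1/m}$ has no zeros or poles on $\HH$, so it too transforms by a character of $\Gamma$ that is trivial on the elements of finite order. Hence $F$ defines a rational character with this property. By Proposition~\ref{prop:characters}, there is a $c'\in\mathcal U$ such that $f:=F/\fg_{c'}$ is invariant under $\Gamma$. Since $f$ has rational coefficients, it lies in $\Q(X)$. Finally, the function
\[
g/f^m\ =\ \fg_c\,\fg_{c'}^{\,m}
\]
has no zeros or poles on $\HH$, and its divisor is $m(D-\dv f)$. So $D-\dv f$ is a cuspidal divisor over $\Q$ that represents $P$. Thus $P\in\cC(X)$.
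\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{cor:CES}}]
We may assume that $N\ge7$. Half of the cusps of $X_1(N)$ are rational, and the others form a single Galois orbit $Z$, which contains the cusp $0$. By Theorem~\ref{thm:main}, it suffices to show that $Z$ is linearly equivalent to a divisor supported on the rational cusps.

Take $c=16\cdot\mathbf 1_{\pm1}-4\cdot\mathbf 1_{\pm2}$. Then $B(c)=N-4$ and $\sum_a c(a)=24$. By \eqref{eq:TL} we have $\nu_c=1$, and so $\fg_c\in\Q(X_1(N))$. By Lemma~\ref{lem:siegel}(c), this modular unit has a simple zero at the cusp $0$, and hence at every point of $Z$.
\end{proof}

\section{Examples}\label{sec:examples}

We illustrate the argument on two curves of genus one. The first shows why Section~\ref{sec:characters} is needed, and the second shows what the exponents see that the logarithmic derivative does not.

\subsection{The case of $N=17$}
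The function $\rho_{17}^{\,s}$ has orders $2s/3$ and $-2s/3$ at the cusps $\infty$ and $0$, and it is invariant under $\Gamma_0(17)$ exactly when $s\in6\Z$. So the class $P$ of $(\infty)-(0)$ has order $m=4$, and we may take $g=\rho_{17}^6$. Its exponent is $2\bmod4$ on the integers prime to $17$, and it is $0$ on the multiples of $17$.

The point $2P$ is nonzero, but its exponent vanishes. As Lemma~\ref{lem:UBD} predicts, the corresponding root $\rho_{17}^3$ is a function on a congruence subgroup. It transforms by the Legendre symbol $\bigl(\frac d{17}\bigr)$, which is the only nontrivial character allowed by \eqref{eq:upper}. Indeed, that bound is $2\cdot\frac44\cdot\frac33=2$.

\subsection{The case of $N=27$}\label{subsec:27}
Here the class of $(\infty)-(0)$ has order $m=3$, and $m^2$ divides the level. We may take
\[
g\ =\ \frac{\eta(3\tau)\,\eta(27\tau)^3}{\eta(\tau)^3\,\eta(9\tau)} .
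\]
Modulo $3$, its exponent is $c(n)=1$ if $3\,\|\,n$ and $c(n)=0$ otherwise. This depends only on $\gcd(n,27)$ and has $c(27)=0$, in agreement with Theorem~\ref{thm:periodic} and Corollary~\ref{cor:weight}. On the other hand, we have
\[
\frac qg\,\frac{dg}{dq}\ =\ 3-\sum_{n\ge1}\Bigl(\sum_{d\mid n}d\,c(d)\Bigr)q^n\ \equiv\ 0\pmod 3 .
\]
So the expansion of the logarithmic derivative modulo $3$ does not detect this point, while the exponent does.

\end{document}
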